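\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{main}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\begin{document}

\title{Metabelian groups and profinite isomorphism}
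\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Finitely generated groups have isomorphic profinite completions exactly when they have the same finite quotients \cite{DFPR}. The \emph{profinite isomorphism problem} for a class of groups asks for an algorithm that recognizes this from presentations. Bridson and Wilton \cite{BW} showed that there is none for the finitely presented residually finite groups. On the positive side, Segal has recently proved

\begin{main}\label{segal}
\emph{\cite{S}} One can decide whether two given virtually polycyclic groups have isomorphic profinite completions.
\end{main}

The second classical family of residually finite soluble groups consists of the finitely generated metabelian groups \cite{H2}. Each of them is finitely presented within the variety of metabelian groups \cite{H1}, and many of their algorithmic problems have been solved \cite{BCR}. They can have infinite rank, and infinitely many of them can share one profinite completion \cite{P}. Earlier work on their completions has dealt with particular families, such as the free metabelian groups \cite{W}, or with particular invariants, such as the Alexander polynomial \cite{U}. Our main result applies to all of them.

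\begin{main}\label{metab}
The profinite isomorphism problem for finitely generated metabelian groups is decidable.
\end{main}

The algorithm is uniform, and takes as input two finite presentations in the variety of metabelian groups. Equivalently, \emph{one can decide whether two arbitrary finitely presented groups have the same finite metabelian quotients}. In this form the result is sharp with respect to derived length:

\begin{main}\label{three}
No algorithm decides whether two finitely presented groups have the same finite soluble quotients of derived length at most $3$.
\end{main}

Theorem \ref{three} is the easy part. It comes from a short encoding of periodic tilings, in the spirit of Slobodskoi's work on finite quotients \cite{Sl}. Theorem \ref{metab} is deduced from a statement about modules.

\begin{main}\label{modules}
There is an algorithm that, given a ring $C$ whose additive group is free of finite rank and two finitely presented $C[\Z^n]$-modules $M,M'$, decides whether there exist $\alpha\in\mathrm{GL}_n(\wh\Z)$ and an $\alpha$-semilinear isomorphism $\wh{M'}\to\wh M$.
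\end{main}

The difficulty lies in $\alpha$. The key step towards Theorem \ref{segal} is that an isomorphism of completions can be adjusted so as to be defined over $\Z$ modulo the Fitting subgroup; this removes all exponentials from the problem. Two examples show what goes wrong in our setting.

\medskip
\emph{Example 1.} Let $M_c=\Z[x^{\pm1}]\oplus\Z[x^{\pm1}]/(11,x-c)$. There is an isomorphism $\wh{M_9}\to\wh{M_3}$ that is semilinear for $x\mapsto x^a$ precisely when $a\equiv2\pmod5$. So $\alpha$ cannot be chosen in $\mathrm{GL}_1(\Z)$.

\medskip
\emph{Example 2.} Let $M$ be the quotient of $\Z[w^{\pm1},x^{\pm1},y^{\pm1},z^{\pm1}]$ by the ideal
\[
(w-2)+(x-1,y-1)^2+\big((x-1)+z(y-1)\big).
\]
The automorphism of $\wh\Z^4$ that fixes $w$ and $y$ and sends $x\mapsto x^a$, $z\mapsto zw^b$ preserves $\wh M$ precisely when $a=2^b$ in $\Z_p$ for every odd prime $p$. So exponential equations over $\wh\Z$ really occur.

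\medskip
We show that nothing worse happens. Near the generic point of a component of its support, $M$ is locally constant along a certain subtorus. In the directions transverse to this subtorus $\alpha$ is forced to be integral, up to constants like the $2^b$ above. This describes the admissible $\alpha$ on an open part of the support, and a finite determinacy argument passes the question on to modules of smaller support. In the end we have finitely many linear and exponential conditions on $\alpha$. Because their solutions form cosets of algebraic groups, the exponentials can be eliminated. As in \cite{S}, the last word then belongs to Ax, whose theorem we need in its first-order form:

\begin{main}\label{ax}
\emph{\cite{A}} One can decide whether a given first-order sentence about valued fields is true in $\QQ_p$ for every prime $p$.
\end{main}

The scheme of running two procedures side by side and finishing with Ax's theorem is taken from \cite{S}; other borrowed ideas are credited where they occur. Neither of Theorems \ref{segal} and \ref{metab} contains the other. We make no claim about running times, or about the ordinary isomorphism problem.

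\section{Strategy of the proofs}

Some notation is collected at the end of this section.

Let $K$ be a number field with ring of integers $\oo$, and let $C$ be an $\oo$-algebra, not necessarily commutative, that is free of finite rank. For a commutative $\oo$-algebra $B$, a \emph{module over} $B$ means a finitely generated $C\otimes_\oo B$-module. Homomorphisms and $\Ext$ are taken over $C\otimes_\oo B$, supports and associated primes in $\Spec B$.

Let $Q,Q'$ be free abelian groups of rank $n$, written multiplicatively. Put $R=\oo[Q]$, $R'=\oo[Q']$, $T=\Spec R$ and $T'=\Spec R'$. The profinite completion of $R$ is $\Lambda=\prod_\mm\Lambda_\mm$, the product of its completions at the maximal ideals. Throughout, $\alpha$ denotes an isomorphism $\wh{Q'}\to\wh Q$, with components $\alpha_p:Q'\otimes\Z_p\to Q\otimes\Z_p$. It identifies $\Lambda$ with the profinite completion of $R'$. For modules $M$ over $R$ and $M'$ over $R'$ we write
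\[
M_\mm=\Lambda_\mm\otimes_RM,\qquad M'_\mm=\Lambda_\mm\otimes_{R'}M'.
\]
We say that $\alpha$ \emph{matches} $M$ with $M'$ if $M_\mm\cong M'_\mm$ for every $\mm$; this means that there is an $\alpha$-semilinear isomorphism $\wh{M'}\to\wh M$. It matches ideals $J,J'$ if $J\Lambda=J'\Lambda$, that is, if it matches $R/J$ with $R'/J'$ (taking $C=\oo$). Matching is unaffected by enlarging $K$ (Lemma \ref{descent}), and by restricting scalars from $\oo$ to $\Z$ while keeping $C$.

We consider two kinds of \emph{basic condition} on $\alpha$.

A \emph{linear condition} is specified by subgroups $L\le Y\le Q$ and $L'\le Y'\le Q'$ and an isomorphism $g:Y'/L'\to Y/L$. It demands that $\alpha$ map $\ol{L'}$ onto $\ol L$ and induce $g$.

An \emph{exponential condition} is specified by the following data.
\begin{itemize}
\item Decompositions $Q=Q_0\times Q_1\times Q_2$ and $Q'=Q_0'\times Q_1'\times Q_2'$, and an isomorphism $\phi:Q'\to Q$ that respects them. Put $P=Q_0Q_1$, $P'=Q_0'Q_1'$.
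\item Homomorphisms $\chi:Q_0\to K^*$ and $\chi':Q_0'\to K^*$ with the same image $\Delta$, and a cofinite set $\Pi$ of primes of $\oo$ at which $\Delta$ consists of units.
\item A closed $K$-subvariety $X$ of $\mathbb L\times\mathbb T$ which is a coset $Sg$ of an algebraic subgroup $S$. Here $\mathbb T=\Hom(Q_1,\Gm)$, and $\mathbb L\le\mathrm{GL}(P\otimes K)$ is the group that stabilizes $Q_0\otimes K$ and acts trivially on the quotient.
\end{itemize}
It makes three demands, of which the first two are linear conditions.
\begin{description}
\item[(E1)] $\alpha$ maps $\ol{Q_0'}$ onto $\ol{Q_0}$ and agrees with $\phi$ on $P'/Q_0'$.
\item[(E2)] $\alpha$ maps $\ol{\ker\chi'}$ onto $\ol{\ker\chi}$ and induces $\chi^{-1}\chi':Q_0'/\ker\chi'\to Q_0/\ker\chi$.
\end{description}
Given these, define $b(\alpha)\in\Hom(Q_1,\wh\Delta)$ by $x\mapsto\chi(x^{-1}\cdot\alpha\phi^{-1}(x))$. For $\PP\in\Pi$ lying over $p$, let $b(\alpha)_\PP\in\mathbb T(K_\PP)$ be its image under $\wh\Delta\to\oo_\PP^*$.
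\begin{description}
\item[(E3)] $g_\PP(\alpha):=\big(\alpha_p\phi^{-1}|_P,\ b(\alpha)_\PP\big)\in X(K_\PP)$ for every $\PP\in\Pi$.
\end{description}
Note that $b(\alpha)_\PP$ depends on all the components of $\alpha$, not only on $\alpha_p$.

The induction will always be in one of two situations.
\begin{description}
\item[Case $p$:] $\oo=\Z$, and $M$ is a nonzero torsion group.
\item[Case $0$:] $K\otimes M\ne0$, and the irreducible components of the supports of $K\otimes M$ and $K\otimes M'$ are geometrically irreducible.
\end{description}
The bulk of the paper, \S\S\ref{rigid}--\ref{charts}, is devoted to

\begin{proposition}\label{step}
There is a procedure that, given $M$ and $M'$, lists quadruples $(\cB,J,J',k)$, where $\cB$ is a finite set of basic conditions, $J,J'$ are ideals of $R,R'$ and $k\in\mathbb N$, in such a way that the following hold.

\emph{(i)} Let $(\cB,J,J',k)$ be listed. If $\alpha$ satisfies $\cB$, matches $J$ with $J'$, and matches $M/J^kM$ with $M'/J'^kM'$, then it matches $M$ with $M'$.

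\emph{(ii)} Suppose that $\alpha$ matches $M$ with $M'$. In Case $p$ or Case $0$ there is a listed quadruple such that $\alpha$ satisfies $\cB$ and matches $J$ with $J'$, and such that $V(J)\subsetneq\Supp M$ in Case $p$, and $V(J)_K\subsetneq\Supp(K\otimes M)$ in Case $0$.
\end{proposition}

The other ingredient is proved in \S\ref{solving}.

\begin{proposition}\label{solve}
There is a procedure that, given a finite set of basic conditions, stops if and only if some $\alpha$ satisfies all of them.
\end{proposition}

\noindent\textbf{Proof of Theorem \ref{modules}.}
Define the \emph{certificates} for a pair of modules by three rules.
\begin{itemize}
\item The empty set is a certificate for $(0,0)$.
\item A certificate for a pair obtained from $(M,M')$ by enlarging $K$, or by restricting scalars to $\Z$, is a certificate for $(M,M')$.
\item If $(\cB,J,J',k)$ is listed for $(M,M')$, and $\cB_1$, $\cB_2$ are certificates for $(R/J,R'/J')$ and $(M/J^kM,M'/J'^kM')$, then $\cB\cup\cB_1\cup\cB_2$ is a certificate for $(M,M')$.
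\end{itemize}
The certificates can be enumerated. By Proposition \ref{step}(i), any $\alpha$ that satisfies one of them matches $M$ with $M'$.

Conversely, if $\alpha$ matches $M$ with $M'$ then it satisfies some certificate. If $M=0$ then $M'=0$. If $M$ is a torsion group, restrict scalars to $\Z$ and use Noetherian induction on $\Supp M$: in Proposition \ref{step}(ii) both new pairs are matched by $\alpha$ and have smaller support. In general, enlarge $K$ so as to be in Case $0$ and argue in the same way, by induction on the support of $\ol\QQ\otimes_\oo M$ in $\Spec\ol\QQ[Q]$.

We now run two procedures.

\medskip
\emph{Procedure 1.} For $k=1,2,\ldots$, look for a semilinear isomorphism between the finite modules obtained from $M'$ and $M$ by factoring out $k$ and the elements $q^k-1$ $(q\in\Z^n)$. Stop if for some $k$ there is none.

\medskip
\emph{Procedure 2.} Enumerate the certificates, and apply Proposition \ref{solve} to all of them in parallel. Stop if one of them is found to be solvable.

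\medskip
By compactness, the first stops exactly when no $\alpha$ matches $M$ with $M'$. The second stops exactly when some $\alpha$ does.

\bigskip
\noindent\textbf{Proof of Theorem \ref{metab}.}
We use the Alexander module, as in \cite{W}. Let $G$ be a finitely generated metabelian group, $D=G/[G,G]$, and $\mathcal A=\Z[D]\otimes_{\Z G}I_G$, where $I_G$ is the augmentation ideal. The module $\mathcal A$ is presented by the Fox derivatives of the given relators. It carries the universal derivation $d:G\to\mathcal A$, and there is an exact sequence
\[
0\to[G,G]\xrightarrow{\ d\ }\mathcal A\xrightarrow{\ \partial\ }\Z[D],\qquad\partial(dg)=\bar g-1
\]
(\cite{HS}, Theorem VI.6.3). Profinite completion of finitely generated $\Z[D]$-modules is exact. As every quotient of $G$ is residually finite, the closure of $[G,G]$ in $\wh G$ is its completion as a module. It follows that $g\mapsto(dg,\bar g)$ induces an isomorphism
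\begin{equation}\label{magnus}
\wh G\cong\{(a,x)\in\wh{\mathcal A}\rtimes\wh D\ :\ \partial a=x-1\},
\end{equation}
both sides being extensions of that completion by $\wh D$. Moreover $\wh G\to\wh{\mathcal A}$ is the universal continuous derivation into a profinite $\wh D$-module.

Let $H$ be a second such group, with data $D',\mathcal A',\partial'$. By (\ref{magnus}) and the universal property, an isomorphism $\wh{D'}\to\wh D$ lifts to an isomorphism $\wh H\to\wh G$ if and only if there is a semilinear isomorphism $\wh{\mathcal A'}\to\wh{\mathcal A}$ that carries $\partial'$ to $\partial$.

We may assume that $D\cong D'$. Write $D=F\times Q$ with $F$ finite and $Q$ free abelian, and let $F'$ be the torsion subgroup of $D'$. There are finitely many complements $Q'$ to $F'$ in $D'$, and their closures are all the closed complements to $F'$ in $\wh{D'}$. So by trying finitely many cases we may fix $Q'$ and an identification $F'=F$, and consider only isomorphisms of the form $1_F\times\alpha$.

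Let $C$ be the ring of upper triangular $2\times2$ matrices over $\Z[F]$. Make $M=\Z[D]\oplus\mathcal A$ into a $C[Q]$-module, the off-diagonal matrix unit acting as $\partial$, and define $M'$ likewise. A semilinear isomorphism $\wh{M'}\to\wh M$ is a pair of semilinear isomorphisms of the summands that intertwines $\partial'$ and $\partial$. The first member of the pair is $1_F\times\alpha$ followed by multiplication by a unit, and we may divide both members by that unit. Thus $1_F\times\alpha$ lifts if and only if $\alpha$ matches $M$ with $M'$. Now apply Theorem \ref{modules}.

\bigskip
\noindent\emph{Some notation}

\medskip
\noindent\begin{tabular}{@{}lp{9.6cm}}
$\ol L$ & closure of $L$ in the profinite completion\\
$K_\PP,\ \oo_\PP$ & completions at the prime $\PP$\\
$V(J)$ & closed set defined by the ideal $J$\\
$A_P$ & the torus $\Hom(Q/P,\Gm)$, for $P$ \emph{isolated} ($Q/P$ torsion-free); it acts on $T$ by translation\\
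$L_\pp$ & kernel of $Q\to(R/\pp)^*$, for a prime ideal $\pp$\\
$Q_0(\pp)$ & the isolated subgroup of those $q\in Q$ whose image in the fraction field of $R/\pp$ is algebraic over the prime field
\end{tabular}

\section{Technicalities}

\subsection{Completions}

The maps $R\to\Lambda_\mm$ are flat, and $J\Lambda\cap R=J$ for each ideal $J$. Finitely generated rings are excellent, so a radical ideal of $R$ generates a radical ideal of $\Lambda_\mm$. Hence $\alpha$ matches the radical ideals of two closed sets exactly when these sets have the same preimage in every $\Spec\Lambda_\mm$; we then say that it matches the sets. Membership, syzygies, $\Ext$ and saturations are computable for modules over finitely generated commutative rings \cite{BCM}, and so are the multiplicative relations among given algebraic numbers \cite{Ma}.

The unit group of a finitely generated domain is finitely generated. In such an abelian group every subgroup is closed in the profinite topology, and its closure is its completion.

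For number fields, the next lemma is a form of the result of Grunewald and Segal \cite{GS} that underlies Theorem \ref{segal}. The argument for $p$-components is the usual one for Leopoldt's conjecture in function fields, \emph{cf.} \cite{Ki}.

\begin{lemma}\label{kummer}
Let $D$ be a regular finitely generated domain, and $v_1,\ldots,v_l$ nontrivial elements of $\wh{D^*}$. Then there is a maximal ideal $\mm$ such that no $v_i$ maps to $1$ in the completion $\wh D_\mm$. If $D$ lies in a number field, there are infinitely many $\mm$ of degree one such that no $v_i$ maps to $1$ in $D/\mm$.
\end{lemma}

\begin{proof}
Let $E$ be the fraction field of $D$. If $v_i$ has finite order then it lies in $D^*$. It is then nontrivial in every $\wh D_\mm$, and in the number field case modulo almost every $\mm$.

Suppose that $E$ has characteristic $p$ and that $v_i$ has nontrivial $p$-component. Then for some $k$ it is congruent, modulo $p^k$th powers, to an element $d\in D^*\smallsetminus D^{*p^k}$. As $D$ is normal, $d$ is not a $p^k$th power in $E$. The fraction field of $\wh D_\mm$ is separable over $E$, by excellence, so $d$ is not a $p^k$th power there either. Thus $v_i\ne1$ in every $\wh D_\mm$.

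Discard the $v_i$ of these two kinds, and let $w$ be the number of roots of unity in $E$. Choose $N$, prime to the characteristic, such that each remaining $v_i$ has order greater than $lw$ in $D^*/D^{*N}$, and represent it there by $d_i\in D^*$. By Schinzel's theorem (\cite{Sch}, Theorem 2), if $d\in E^*$ is an $N$th power in $E(\mu_N)$ then $d^w$ is an $N$th power in $E$. So each $d_i$ has order greater than $l$ modulo $N$th powers in $E(\mu_N)$. A finite group is not the union of $l$ subgroups of index greater than $l$. Hence some automorphism of $E(\mu_N,d_i^{1/N}:i)$ over $E(\mu_N)$ moves every $d_i^{1/N}$. By the Chebotarev theorem for schemes of finite type over $\Z$ \cite{Se}, it is the Frobenius element at a set of maximal ideals of positive density. Modulo such an ideal no $v_i$ is an $N$th power.
\end{proof}

Applying this with $l=1$ to a regular localization of $R/\pp$ gives
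\begin{equation}\label{kernel}
\ker\big(\wh Q\to(\Lambda/\pp\Lambda)^*\big)=\ol{L_\pp}\quad\text{for every prime ideal }\pp.
\end{equation}

\subsection{Local isomorphism}

\begin{lemma}\label{descent}
Let $F,F'$ be modules over a Noetherian local ring $(B,\mathfrak n)$. Each of the following implies that $F\cong F'$:

\emph{(i)} each of $F,F'$ is a quotient of the other;

\emph{(ii)} $F/\mathfrak n^kF\cong F'/\mathfrak n^kF'$ for all $k$;

\emph{(iii)} $B_1\otimes F\cong B_1\otimes F'$ for some flat local homomorphism $B\to B_1$ of Noetherian local rings.
\end{lemma}

\begin{proof}
Noetherian modules are Hopfian, which gives (i), and (ii) is proved in \cite{Gu}. For (iii) we may assume by (ii) that $B$ is Artinian, and then, localizing at a minimal prime, that $B_1$ is Artinian. Now $\Hom(N,F)$ and $\Hom(N,F')$ have equal length for every module $N$, and by Auslander's theorem \cite{Bo} this forces $F\cong F'$.
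\end{proof}

For modules $F,F'$ over a Noetherian ring $B$, let $\ii(F,F')$ be the ideal generated by those $c\in B$ for which there are homomorphisms $f:F\to F'$ and $f':F'\to F$ with $ff'=c$ and $f'f=c$. Any base change carries $\ii(F,F')$ into the corresponding ideal. Clearing denominators shows that $V(\ii(F,F'))$ is the set of points at which the localizations of $F$ and $F'$ are not isomorphic. So the \emph{isomorphism locus} is open, and by Lemma \ref{descent}(iii) it is compatible with flat base change.

Below, $\Omega$ is an algebraically closed field of characteristic $p$, with Witt ring $W(\Omega)$, and square brackets denote Teichm\"uller lifts.

\begin{lemma}\label{generic}
Let $F,F'$ be modules over a finitely generated $B$-algebra. Suppose that either

\emph{(a)} $B$ is a Noetherian domain, and $\mathfrak a$ ranges over its maximal ideals; or

\emph{(b)} $B$ is the coordinate ring of a split torus $A$ over $W(\Omega)$, the modules are killed by a power of $p$, and $\mathfrak a$ ranges over the ideals of the sections $[t]$, $t\in A(\Omega)$.

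Then for all $\mathfrak a$ (respectively $t$) in a dense open set, $F$ and $F'$ are isomorphic at every point over $\mathfrak a$ at which $F/\mathfrak aF$ and $F'/\mathfrak aF'$ are isomorphic.
\end{lemma}

\begin{proof}
A presentation of $F$ exhibits $\Hom(F,F')$ as the kernel of a map $F'^{\,r}\to F'^{\,s}$; let $N$ be its cokernel. Then $\Hom(F,F')\to\Hom(F,F'/\mathfrak aF')$ is onto whenever $\mathrm{Tor}_1^B(N,B/\mathfrak a)=0$. In case (a) this holds on a dense open set, by generic flatness. In case (b), the finitely many modules $p^iN/p^{i+1}N$ are flat over a dense open subset of $A_\Omega$. As $\mathfrak a$ is generated by a sequence that is regular on both $B$ and $B/pB$, the Tor group again vanishes for $t$ in this subset. The same applies with $F,F'$ interchanged. So an isomorphism at a point of the fibre, and its inverse, lift to homomorphisms. These are surjective at that point by Nakayama's lemma, and Lemma \ref{descent}(i) applies.
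\end{proof}

The next lemma is a relative of the lifting theorems in \cite{E} and \cite{Gu}. What matters for us is that $k$ is independent of $B$ and $F$.

\begin{lemma}\label{determinacy}
Given a module $M$ over $R$ and an ideal $J$, one can compute $k$ with the following property. Let $B$ be a flat Noetherian $R$-algebra, and $F$ a module over $B$ with $JB\subseteq\ii(B\otimes M,F)$. Then every homomorphism $F\to B\otimes M/J^kM$ agrees modulo $J$ with a homomorphism $F\to B\otimes M$.
\end{lemma}

\begin{proof}
Write $N_B=B\otimes N$. Fix $c\in J$ and a module $N$ over $R$, and let $\ol N$ be $N$ modulo its $c$-power torsion. Compute $t\ge1$ such that $c^t$ kills the $c$-power torsion of both $N$ and $\Ext^1(M,\ol N)$. Multiplication by $c$ on $F$ factors through a finite direct sum of copies of $M_B$. So, by flatness, $c^{t+1}$ kills the $c$-power torsion of $\Ext^1(F,\ol N_B)$.

For $r\ge t$ there is an exact sequence $0\to\ol N\xrightarrow{c^r}N\to N/c^rN\to0$. The obstruction to lifting $f:F\to(N/c^rN)_B$ is a class $o\in\Ext^1(F,\ol N_B)$ killed by $c^r$, and the obstruction to lifting $f$ modulo $c^t$ is $c^{r-t}o$. Hence, for $r=r(c,N):=2t+1$, every such $f$ agrees modulo $c$ with a homomorphism $F\to N_B$.

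Now let $J=(c_1,\ldots,c_l)$. Put $N_0=M$, $r_i=r(c_i,N_{i-1})$ and $N_i=N_{i-1}/c_i^{r_i}N_{i-1}$, and take $k=\sum r_i$. A homomorphism as in the statement induces one into $(N_l)_B$. We lift it in turn to $(N_{l-1})_B,\ldots,(N_0)_B$, never changing it modulo $J$.
\end{proof}

\subsection{Constancy along a group}

Let $H$ be a smooth affine group scheme with geometrically connected fibres, over $\oo$, a field or $W(\Omega)$. Let it act on the right on an affine scheme $Z$ of finite type, and let $F$ be a module on $Z$. Let $F_0,F_1$ be the pullbacks of $F$ to $Z\times H$ under $(z,h)\mapsto z$ and $(z,h)\mapsto zh$, and let $\cO$ be their isomorphism locus. We say that $F$ is \emph{$H$-constant at $z$} if $(z,1)\in\cO$. This is an open condition on $z$.

\begin{lemma}\label{constant}
\emph{(i)} If $(z,h)\in\cO$ then $F$ is $H$-constant at $z$.

\emph{(ii)} If $F$ is $H$-constant at $z$ and at $zh$ then $(z,h)\in\cO$.

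\emph{(iii)} If $F$ is $H$-constant at $\eta$, and $\Ext^1(F,F)$ has no associated point other than $\eta$ in an open set $U$, then $F$ is $H$-constant at every point of $U$.
\end{lemma}

\begin{proof}
We work with geometric points. If $(z,h)\in\cO$ then $(zh,h^{-1})\in\cO$. If also $(zh,h_1)\in\cO$ then $(z,hh_1)\in\cO$, because the multiplication map $Z\times H\times H\to Z\times H$ is flat. This gives (i). In (ii), the sets $\{h_1:(z,hh_1)\in\cO\}$ and $\{h_1:(zh,h_1)\in\cO\}$ are nonempty and open in an irreducible variety. So they meet, and the claim follows.

For (iii), let $I$ be the ideal of $Z\times\{1\}$, and regard $F_1/I^iF_1$ as a module on $Z$ via the projection. The kernel of $F_1/I^{i+1}F_1\to F_1/I^iF_1$ is $F\otimes I^i/I^{i+1}$, which is locally a direct sum of copies of $F$. At $\eta$ this surjection splits, as the corresponding one for $F_0$ does. Localize at $z\in U$. The obstruction to lifting a homomorphism $F\to F_1/I^iF_1$ one step further lies in a direct sum of copies of $\Ext^1(F,F)$. It vanishes at the only possible associated point, so it is zero. Thus the identity map of $F=F_1/IF_1$ lifts to every order. The lifts extend to maps $F_0/I^iF_0\to F_1/I^iF_1$ that are bijective on the graded pieces, and Lemma \ref{descent}(ii) applies.
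\end{proof}

Following \cite{R}, we say that an ideal $J$ of $R$ is \emph{controlled} by $Y\le Q$ if it is generated by $J\cap\oo[Y]$; equivalently, if it is homogeneous for the grading by $Q/Y$. The radical ideal of an $A_P$-stable closed set is controlled by $P$. If $M$ is $A_P$-constant at a minimal prime $\pp$ of its support, then $A_P$ moves $V(\pp)$ within $\Supp M$. Hence $V(\pp)$ is $A_P$-stable, and $P$ controls $\pp$.

\section{Rigidity}\label{rigid}

A \emph{link} between ideals $J$ of $R$ and $J'$ of $R'$ is a linear condition $(L,Y,L',Y',g)$ with the following property: $J\supseteq L-1$ and $J'\supseteq L'-1$, and the images of $J,J'$ in $\oo[Q/L]$, $\oo[Q'/L']$ are generated by ideals of $\oo[Y/L]$, $\oo[Y'/L']$ that correspond under $g$. Any $\alpha$ that satisfies a link matches $J$ with $J'$.

\begin{proposition}\label{rigidity}
Suppose that $\alpha$ matches $M$ with $M'$, in Case $p$ or Case $0$. Let $\pp$ be a minimal prime of $\Supp M$, with $\pp\cap\oo=0$ in Case $0$. Then there is a minimal prime $\pp'$ of $\Supp M'$ such that, writing $Q_0=Q_0(\pp)$ and $Q_0'=Q_0(\pp')$,

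\emph{(i)} $\alpha$ satisfies a link between $\pp$ and $\pp'$ with $L=L_\pp$, $L'=L_{\pp'}$, $Y\ge Q_0$ and $Y'\ge Q_0'$;

\emph{(ii)} $\alpha(\ol{Q_0'})=\ol{Q_0}$;

\emph{(iii)} $M$ is $A_P$-constant at $\pp$ and $M'$ is $A_{P'}$-constant at $\pp'$, where
\[
P=Q\cap\alpha(Q')\ol{Q_0},\qquad P'=Q'\cap\alpha^{-1}(Q)\ol{Q_0'}.
\]
\end{proposition}

Given (ii), it is clear that $P$ and $P'$ are isolated and that $\alpha$ induces an isomorphism $P'/Q_0'\to P/Q_0$.

In both cases we put $Y'=Q'\cap\alpha^{-1}(Q\ol{L_\pp})$, and find a minimal prime $\pp'$ such that
\begin{equation}\label{half}
\pp'\text{ is controlled by }Y'\quad\text{and}\quad\pp'\Lambda\subseteq\pp\Lambda.
\end{equation}
The same argument applied to $\alpha^{-1}$ and $\pp'$ then gives a minimal prime $\pp_1$ of $\Supp M$ with $\pp_1\Lambda\subseteq\pp'\Lambda\subseteq\pp\Lambda$. So $\pp_1=\pp$ and $\pp\Lambda=\pp'\Lambda$. By (\ref{kernel}), $\alpha(\ol{L_{\pp'}})=\ol{L_\pp}$. Thus $\alpha$ induces an isomorphism $g:Y'/L_{\pp'}\to Y/L_\pp$, where $Y=Q\cap\alpha(Q')\ol{L_\pp}$ controls $\pp$. The equality $\pp\Lambda=\pp'\Lambda$ shows that this is a link. The remaining assertions will be checked along the way.

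\subsection{Positive characteristic}

Here $\oo=\Z$. Let $p$ be the characteristic of $R/\pp$; replacing $M,M'$ by their $p$-primary parts, we assume that both are killed by a power of $p$. Take $\Omega$ of cardinality greater than the continuum.

For $z\in T(\Omega)=\Hom(Q,\Omega^*)$, the \emph{germ} $M\langle z\rangle$ is the base change of $M$ along $q\mapsto[z(q)]q$ to the localization of $W(\Omega)[Q]$ at $(p,Q-1)$. In other words, we translate $z$ to the identity and localize there.

\begin{lemma}\label{germs}
The Zariski closure of $\Sigma=\{t\in T(\Omega):M\langle zt\rangle\cong M\langle z\rangle\}$ is a finite union of cosets of a subtorus $A$, and $M$ is $A$-constant at $z$.
\end{lemma}

\begin{proof}
Let $t\in\Sigma$. An isomorphism of germs spreads to a neighbourhood, so $M\langle ztu\rangle\cong M\langle zu\rangle$ for all $u$ near $1$. Hence $\Sigma$ and $t^{-1}\Sigma$ coincide near $1$, and so do their closures. Some $t\in\Sigma$ lies on only one component of the closure. Therefore $1$ lies on only one component $A$, and the component through any $t\in\Sigma$ is $tA$. In particular $tA=A$ for all $t$ in the dense subset $\Sigma\cap A$ of $A$. So $A$ is a subtorus, and every component is a coset of it.

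Apply Lemma \ref{generic}(b) to the two pullbacks of $M$ to $T\times A$ over $W(\Omega)$. It shows that $(z,t)\in\cO$ for some $t\in\Sigma\cap A$. Now use Lemma \ref{constant}(i), and descend along the flat map $\Z\to W(\Omega)$.
\end{proof}

Let $D$ be a regular localization of $R/\pp$ at one element, and fix an embedding $D\subseteq\Omega$; it defines a point $z\in T(\Omega)$. Consider all pairs $(\mm,j)$, where $\mm$ is a maximal ideal of $D$ and $j:\wh D_\mm\to\Omega$ is an embedding that extends the given one. Each pair defines a point $z'=j\circ\alpha\in T'(\Omega)$. The prime $\pp\Lambda_\mm$ is minimal in the support of $M_\mm\cong M'_\mm$. So, by going-down, the kernel of $z':R'\to\Omega$ is a minimal prime of $\Supp M'$.

\medskip
\emph{Claim: the germs $M'\langle z'\rangle$ are all isomorphic.}

\medskip
Let $k\ge1$, and write $\bar q$ for the image of $q\in\wh Q$ in $Q/Q^{p^k}$. The map $q\mapsto[q]\bar q$ is a continuous homomorphism from $\wh Q$ to the units of the profinite ring $W_k(\wh D_\mm)[Q/Q^{p^k}]$, so it extends to $\Lambda$. Composing with $j$ we obtain a ring homomorphism
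\[
\Lambda\to W_k(\Omega)[Q/Q^{p^k}],\qquad q\mapsto[z(q)]\bar q,\qquad\alpha(q')\mapsto[z'(q')]\,\ol{\alpha(q')}.
\]
Change base along it in $\Lambda\otimes M\cong\Lambda\otimes M'$. The result says that the reduction of $M\langle z\rangle$ to this ring is isomorphic to the corresponding reduction of $M'\langle z'\rangle$, transported by $\alpha$ modulo $p^k$. The former does not depend on $(\mm,j)$, so neither does the latter. The claim follows by Lemma \ref{descent}(ii).

\medskip
Fix one pair $(\mm_0,j_0)$, with point $z_0'$ and minimal prime $\pp'$. Let $A_{P_1'}$ be the subtorus given by Lemma \ref{germs} for $M'$ at $z_0'$. Then $M'$ is $A_{P_1'}$-constant at $\pp'$, so $P_1'$ controls $\pp'$. By the claim and that lemma, the points $z'$ have only finitely many restrictions $\tau_1,\ldots,\tau_l$ to $P_1'$. Their values are algebraic over $D$, since an element of $\wh D_\mm$ that is transcendental over $D$ has infinitely many images as $j$ varies.

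Choose a regular finitely generated domain $D_1\subseteq\Omega$, flat over $D$, that contains these values. Each completion of $D_1$ at a maximal ideal contains some $\wh D_\mm$, and embeds in $\Omega$ over $D_1$. So in each such completion $\alpha|_{P_1'}$ coincides with one of the $\tau_i$. If for every $i$ there were $q_i'\in P_1'$ with $\alpha(q_i')\ne\tau_i(q_i')$ in $\wh{D_1^*}$, this would contradict Lemma \ref{kummer}. Hence $\alpha|_{P_1'}=\tau_i$ in $\wh{D_1^*}$ for a single $i$. As $Q/L_\pp$ is closed in $D_1^*$, it follows that $P_1'\le Y'$.

Let $f\in\pp'\cap\Z[P_1']$. The image of $\alpha(f)$ in $\Lambda/\pp\Lambda$ now lies in $R/\pp$, and it is killed by $j_0$, so it is zero. This proves (\ref{half}).

Finally, $Q_0/L_\pp$ and $Q_0'/L_{\pp'}$ are the torsion subgroups of $\wh Q/\ol{L_\pp}$ and $\wh{Q'}/\ol{L_{\pp'}}$. So $\alpha$ maps one onto the other, which completes (i) and gives (ii). Also $P'=Y'\ge P_1'$. So (iii) holds for $M'$, and by symmetry for $M$.

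\subsection{Characteristic zero}

Let $V=V(\pp)$. As $V_K$ is geometrically irreducible, $Q_0$ is the group of characters that are constant on it. Let $\chi:Q_0\to K^*$ give their values, and put $\Delta=\chi(Q_0)$.

We reduce modulo primes $\PP$ of degree one, discarding finitely many as necessary. The components of $\Supp M/\PP M$ are then the reductions of the components of $\Supp M$ that dominate $\Spec\oo$, and likewise for $M'$. Moreover $Q_0(V_\PP)=Q_0$. Indeed $A_{Q_0}$ is the closure of $(VV^{-1})^r$ for large $r$, and this persists modulo almost all primes.

Apply the positive characteristic case to $M/\PP M$ and $M'/\PP M'$. For each $\PP$ we obtain a component $V'$ of $\Supp M'$, possibly depending on $\PP$, such that $\alpha$ matches $V_\PP$ with $V'_\PP$. We also obtain a subgroup $Q_0'$ with $\alpha(\ol{Q_0'})=\ol{Q_0}$; this equation shows that $Q_0'$, and hence $P$ and $P'$, do not depend on $\PP$. Further, $V'_\PP$ is $A_{P'}$-stable, and $M/\PP M$ is $A_P$-constant at the generic point of $V_\PP$. By Lemma \ref{generic}(a) over $\oo$, $M$ is $A_P$-constant at that point for almost all $\PP$, and therefore at $\pp$.

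It remains to show that one $V'$ serves for all primes. Identify $Q'$ with $Q$ by an isomorphism that takes $Q_0'$ to $Q_0$ and $P'$ to $P$, and agrees with $\alpha$ on $P'/Q_0'$. Define $u:P\to\wh\Delta$ by $u(q)=\chi(q^{-1}\alpha(q))$. Extend it to $Q$, trivially on a complement to $P$, and let $u_\PP\in T(\mathbb F_p)$ be its reduction modulo $\PP$. For $\zeta\in V_\PP(\ol{\mathbb F}_p)$, the points $\zeta\circ\alpha$ and $\zeta u_\PP$ agree on $P$. Since $V_\PP$ and $V'_\PP$ are $A_P$-stable, we get
\[
V_\PP\,u_\PP=V'_\PP.
\]

The stabilizer of $V_K$ in $T_K$ is $\Hom(Q/Y_1,\Gm)$ for some $Y_1$ with $Q_0\le Y_1\le P$. For each component $V'$, the set $\{t:V_Kt=V'_K\}$ is either empty or is defined by $t|_{Y_1}=\tau_{V'}$, for a certain $\tau_{V'}:Y_1\to K^*$. The same description holds modulo almost all primes. So modulo almost every prime of degree one, $u|_{Y_1}$ is congruent to one of the finitely many $\tau_{V'}$. Apply Lemma \ref{kummer} to a ring of $S$-integers whose units include $\Delta$ and all values of the $\tau_{V'}$. It gives a single $V'=V(\pp')$ with $u|_{Y_1}=\tau_{V'}$.

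The values of $u$ on $Y_1$ thus lie in $\wh\Delta\cap K^*=\Delta$, which says that $Y_1\le Y'$. As $V'_K$ is a translate of $V_K$, we have $Q_0(\pp')=Q_0'$, and $\pp'$ is controlled by $Y_1$. For $f\in\pp'\cap\oo[Y_1]$, the image of $\alpha(f)$ in $\Lambda/\pp\Lambda$ is the function $z\mapsto f(z\tau_{V'})$ on $V$, which is zero. This proves (\ref{half}). We have also shown (ii), the inclusion $Q_0'\le Y'$, and (iii) for $M$. The rest follows by symmetry, and Proposition \ref{rigidity} is established.

\section{Charts}\label{charts}

In this section we prove Proposition \ref{step}. The idea is to replace $\Lambda$, on an open part of the support, by a finitely generated ring.

\subsection{The list}

Suppose given an exponential condition and an integer $s\ge1$. Let $y_1,\ldots,y_d$ be a basis of $Q_0$, put $\delta_j=\chi(y_j)^{-1}y_j-1$, and let
\[
\cR=K[Q]/(\delta_1,\ldots,\delta_d)^s.
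\]
For a vector $c=\sum c_jy_j$ in an extension of scalars of $Q_0$, write $(1+\delta)^c=\prod(1+\delta_j)^{c_j}$, expanded by the binomial series. Put $A=A_P$. The group $\mathbb G=\mathbb L\times\mathbb T\times A$ acts on $\cR$, the element $(a,u,t)$ acting by
\[
y\mapsto\chi(y)(1+\delta)^{ay},\qquad x\mapsto x\,u(x)(1+\delta)^{ax-x},\qquad q\mapsto q\,t(q)
\]
for $y\in Q_0$, $x\in Q_1$, $q\in Q_2$. So $\mathbb G$ acts on the right on $Z=\Spec\cR$. We identify $\cR$ with the analogous quotient of $K[Q']$, by $y'\mapsto\chi'(y')(1+\delta)^{\phi y'}$ on $Q_0'$ and by $\phi$ on $Q_1'Q_2'$.

Let $\oo_\Pi\subseteq K$ be the ring of elements integral at all primes in $\Pi$. Let $B$ be the $\oo_\Pi$-subalgebra of $K[X]$ generated by the entries $c$ of $a$, their binomial coefficients $\binom ci$ for $i<s$, the element $(\det a)^{-1}$, and the values of $u$. Put
\[
\cE=B[A]\otimes_{\oo_\Pi}\oo_\Pi[Q]/(\delta_1,\ldots,\delta_d)^s,
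\]
where $B[A]$ is the coordinate ring of $A$ over $B$. Then $\cE$ is a finitely generated ring, and $\Spec(K\otimes\cE)=Z\times X\times A$. The maps $(z,g)\mapsto z$ and $(z,g)\mapsto zg$, for $g\in X\times A$, come from ring homomorphisms $R\to\cE$ and $R'\to\cE$.

A \emph{chart} consists of ideals $\pp,\pp'$, a link between them, an integer $s$, and a ring $\cE$ and a set of conditions $\cB$ of one of two types.
\begin{description}
\item[Type $p$.] The link has $L-1\subseteq\pp^s$. The set $\cB$ consists of the link, and
\[
\cE=\oo[Q/L]\otimes_{\oo[Y/L]}\oo[Q'/L'].
\]
\item[Type $0$.] An exponential condition is given, such that each $\delta_j$ lies in $\pp\oo_\Pi[Q]$ and $\pp+\PP R=R$ for $\PP\notin\Pi$. The set $\cB$ consists of this condition and the link, and $\cE$ is the ring constructed above.
\end{description}

\begin{lemma}\label{chartmap}
If $\alpha$ satisfies $\cB$ then $\pp\Lambda=\pp'\Lambda$, and for each $\mm$ there is a homomorphism $\cE\to\Lambda_\mm/\pp^s\Lambda_\mm$ compatible with the maps from $R$ and $R'$.
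\end{lemma}

\begin{proof}
Only type $0$ needs comment, and only when $\mm\supseteq\pp$. Then $\PP=\mm\cap\oo$ lies in $\Pi$, and evaluation at $g_\PP(\alpha)$ maps $B$ into $\oo_\PP$. Send the coordinate $t(q)$ of $A$ to $q^{-1}\alpha\phi^{-1}(q)$, for $q\in Q_2$. Modulo $(\delta_1,\ldots,\delta_d)^s\Lambda_\mm$, an element $v\in\ol{Q_0}$ with $p$-component $v_p$ equals $\chi(v)_\PP(1+\delta)^{v_p}$. Together with (E1) and (E2), this gives the required compatibility.
\end{proof}

We enumerate all charts, together with all ideals $J,J'$ and integers $e\geq1$ such that
\begin{equation}\label{test}
J^e\pp^sM=0,\qquad J'^e\pp'^sM'=0,\qquad(JJ')^e\cE\subseteq\ii(\cE\otimes_RM,\ \cE\otimes_{R'}M').
\end{equation}
This can be done effectively; the last inclusion, when true, is witnessed by finitely many matrix identities over $\cE$. For each item we list $(\cB,J,J',k)$, where $k$ is so large that the conclusion of Lemma \ref{determinacy} holds for $(M,J^{4e})$ and $(M',J'^{4e})$, with $J^k$ and $J'^k$ in place of the powers of $J^{4e}$ and $J'^{4e}$.

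\medskip
\noindent\textbf{Proof of Proposition \ref{step}(i).}
By Lemma \ref{chartmap} and (\ref{test}),
\[
J^{2e}\Lambda_\mm\subseteq\ii(M_\mm/\pp^sM_\mm,\ M'_\mm/\pp^sM'_\mm).
\]
Multiplication by an element of $J^e$ induces maps $M_\mm/\pp^sM_\mm\to M_\mm$ and $M'_\mm/\pp^sM'_\mm\to M'_\mm$. Composing with these, we get $J^{4e}\Lambda_\mm\subseteq\ii(M_\mm,M'_\mm)$. If $J\not\subseteq\mm$ then $M_\mm\cong M'_\mm$ at once. Otherwise, apply Lemma \ref{determinacy} to the isomorphism $M'_\mm/J^kM'_\mm\to M_\mm/J^kM_\mm$. It gives a homomorphism $M'_\mm\to M_\mm$, which is onto by Nakayama's lemma. Symmetrically, $M'_\mm$ is a quotient of $M_\mm$. So $M_\mm\cong M'_\mm$.

\subsection{Finding a chart}

We turn to Proposition \ref{step}(ii). Take $\pp,\pp',Q_0,Q_0',P,P'$ as in Proposition \ref{rigidity}, and put $V=V(\pp)$, $V'=V(\pp')$, $A=A_P$.

\medskip
\emph{Step 1: removing the singular part.}
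Let $U\subseteq T$ be the complement of the closures of all associated primes of $M\oplus\Ext^1(M,M)$ other than $\pp$. Define $U'$ similarly. Then $\pp\in U$, $\Supp M\cap U\subseteq V$ and $T\smallsetminus U\subseteq\Supp M$.

The associated primes of $M_\mm\oplus\Ext^1(M_\mm,M_\mm)$ are the minimal primes over the ideals $\mathfrak q\Lambda_\mm$, as $\mathfrak q$ runs over the associated primes of $M\oplus\Ext^1(M,M)$. So the preimage of $T\smallsetminus U$ in $\Spec\Lambda_\mm$ is determined by $M_\mm$ and $\pp\Lambda_\mm$. Therefore $\alpha$ matches $T\smallsetminus U$ with $T'\smallsetminus U'$. Choose $s$ such that $\pp^sM$ vanishes on $U$ and $\pp'^sM'$ vanishes on $U'$.

\medskip
\emph{Step 2: the setting.}
In Case $p$, choose $r$ such that $L=Q_0^r$ and $L'=Q_0'^{\,r}$ satisfy $L-1\subseteq\pp^s$ and $L'-1\subseteq\pp'^s$. Then $\alpha$ induces an isomorphism $P'/L'\to P/L$. This is a link between $\pp$ and $\pp'$, and it defines a chart of type $p$ whose condition $\alpha$ satisfies. Extend it to an isomorphism $Q'/L'\to Q/L$, and so identify $\Z[Q'/L']$ with $\cR:=\Z[Q/L]$. With $Z=\Spec\cR$ we have $\Spec\cE=Z\times A$, the maps to $T$ and $T'$ being $(z,t)\mapsto z$ and $(z,t)\mapsto zt$.

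In Case $0$, choose decompositions of $Q,Q'$ with $P=Q_0Q_1$ and $P'=Q_0'Q_1'$, and an isomorphism $\phi$, such that (E1) holds. Let $\chi,\chi'$ give the values of $Q_0,Q_0'$ on $V,V'$. The link in Proposition \ref{rigidity}(i) shows that they have the same image and that (E2) holds. Let $\Pi$ be the set of primes $\PP$ with $\pp+\PP R\ne R$. It is cofinite, $\Delta$ consists of units at these primes, and $\delta_j\in\pp\oo_\Pi[Q]$. We now have $\cR$, $Z$, $\mathbb G$ and the points $g_\PP(\alpha)$; the coset $X$ will be defined in Step 4.

In both cases put $F=\cR\otimes M$ and $F'=\cR\otimes M'$, and regard $V,V',U,U'$ as subsets of $Z$, by passing to generic fibres in Case $0$. Let $\eta,\eta'$ be the generic points of $V,V'$, also after extensions of $K$. On $U$ the module $F$ coincides with $M$, or with $K\otimes M$. As $\Ext^1$ over a quotient ring embeds in $\Ext^1$ over the ring itself, $\eta$ is the only possible associated point of $\Ext^1(F,F)$ in $U$. The same holds for $F'$, $\eta'$ and $U'$.

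\medskip
\emph{Step 3: a generic isomorphism.}
Put $g=1$ in Case $p$. In Case $0$, let $\PP\in\Pi$, put $g=g_\PP(\alpha)$, and work over $K_\PP$. We claim that
\begin{equation}\label{geniso}
Vg=V',\qquad F\cong g^*F'\text{ at }\eta.
\end{equation}
Choose a maximal ideal $\mm\supseteq\pp$, lying over $\PP$ in Case $0$. Localize $\Lambda_\mm$ at a minimal prime over $\pp\Lambda_\mm=\pp'\Lambda_\mm$, and tensor over $R$ with $\cR$, to get a local ring $E$. The maps from $R$ and $R'$ give two flat morphisms $\iota,\iota':\Spec E\to Z$, which send the closed point to $\eta$ and $\eta'$ respectively. We have $\iota^*F\cong\iota'^*F'$, because $M_\mm\cong M'_\mm$.

The computation in Lemma \ref{chartmap} shows that $\iota'=\iota gt$ for some $t\in A(E)$. As $V$ and $V'$ are $A$-stable, it follows that $Vg=V'$, so $\iota g$ also sends the closed point to $\eta'$. Since $F'$ is $A$-constant at $\eta'$, Lemma \ref{constant}(ii) gives $\iota'^*F'\cong(\iota g)^*F'$. Thus $\iota^*F\cong\iota^*g^*F'$, and (\ref{geniso}) follows by Lemma \ref{descent}(iii).

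\medskip
\emph{Step 4: the coset.}
In Case $p$, put $\wt X=H=H'=A$.

In Case $0$, let $\wt X$ be the set of $g\in\mathbb G(\mathbb C)$ that satisfy (\ref{geniso}). It is nonempty by Step 3. It is a coset $\wt Sg$ of the group
\[
\wt S=\{h\in\mathbb G(\mathbb C):Vh=V,\ F\cong h^*F\text{ at }\eta\}.
\]
Let $H$ be the identity component of the Zariski closure of $\wt S$. By Lemma \ref{generic}(a), $(\eta,h)\in\cO$ for some $h\in\wt S\cap H$, so $F$ is $H$-constant at $\eta$. Lemma \ref{constant}(ii) then shows that $H\subseteq\wt S$; so $\wt S$ is closed. In the same way $A\subseteq\wt S$. Being stable under $\mathrm{Aut}(\mathbb C/K)$, both $\wt S$ and $\wt X$ are defined over $K$, and $\wt X=X\times A$ for a coset $X\subseteq\mathbb L\times\mathbb T$.

This completes the data of an exponential condition, which $\alpha$ satisfies by Step 3. With the link of Proposition \ref{rigidity}(i) it forms a chart of type $0$. Put $H'=g^{-1}Hg$, for any $g\in\wt X$; then $F'$ is $H'$-constant at $\eta'$.

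In both cases, Lemma \ref{constant}(iii) now shows that $F$ is $H$-constant throughout $U$ and that $F'$ is $H'$-constant throughout $U'$.

\medskip
\emph{Step 5: spreading the isomorphism.}
Let $Hg_1,\ldots,Hg_l$ be the components of $\wt X$. Here we work over $\ol K$ in Case $0$, while $l=1$ and $g_1=1$ in Case $p$. Let $U_0$ be the open set of those $z\in U$ such that, for every $i$, we have $zg_i\in U'$ and $F\cong g_i^*F'$ at $z$. It contains $\eta$. So $V\smallsetminus U_0H$ is a proper closed $H$-stable subset of $V$. In Case $p$, call it $W$. In Case $0$, let $W$ be the union of its finitely many translates under $\wt S$ and their Galois conjugates. Put $W'=Wg$ for $g\in\wt X$; this does not depend on $g$.

\medskip
\emph{Claim: the pullbacks of $F$ and $F'$ to $Z\times\wt X$ are isomorphic at each point $(z,g)$ with $z\in U\smallsetminus W$ and $zg\in U'$.}

\medskip
If $z\notin V$ then $zg\notin V'$, and both modules vanish there. Otherwise, say $g\in Hg_i$, and choose a geometric point $h$ of $H$ with $zh\in U_0$. Near the point $(z,g,h)$ of $Z\times Hg_i\times H$, consider the pullbacks of
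\[
F\text{ along }z,\qquad F\text{ along }zh,\qquad F'\text{ along }zhg_i,\qquad F'\text{ along }zg.
\]
The first two are isomorphic by Lemma \ref{constant}(ii) for $H$. The middle two are isomorphic by the definition of $U_0$. The last two are isomorphic by Lemma \ref{constant}(ii) for $H'$, because $(hg_i)^{-1}g\in H'$. The projection that forgets $h$ is flat, and the claim follows.

\medskip
\emph{Step 6: the ideals.}
We check that $\alpha$ matches $W$ with $W'$, taking their closures in $T,T'$ in Case $0$. Both sets are $A$-stable, so their ideals are controlled by $P$ and $P'$. In Case $p$, the link of the chart is therefore a link between these ideals as well. In Case $0$, both ideals contain $\pp\Lambda=\pp'\Lambda$, so we need only consider $\mm\supseteq\pp$, lying over $\PP$ and $p$ say. On $K[P']$, the map to $(\Lambda_\mm/\pp\Lambda_\mm)[1/p]$ given by $\alpha$ agrees with the one given by $g_\PP(\alpha)\in X(K_\PP)$. So the two ideals generate the same ideal of $\Lambda_\mm[1/p]$. The quotient of $\Lambda_\mm$ by either of them is torsion-free, so they generate the same ideal of $\Lambda_\mm$.

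Let $J_0$ and $J_0'$ be the radical ideals of $(T\smallsetminus U)\cup W$ and $(T'\smallsetminus U')\cup W'$. They are matched by $\alpha$, and $V(J_0)$ is a closed subset of $\Supp M$ that does not contain $\pp$. Some power of $J_0$ kills $\pp^sM$, and similarly for $M'$. By Step 5, the pullbacks of $M$ and $M'$ are isomorphic outside $V(J_0J_0')$, on $\Spec\cE$ in Case $p$ and on $\Spec(K\otimes\cE)$ in Case $0$.

In Case $p$, therefore, (\ref{test}) holds with $J=J_0$, $J'=J_0'$ and $e$ large. In Case $0$ it holds with $J=NJ_0$ and $J'=NJ_0'$, for a suitable positive integer $N$ and $e$ large. The resulting quadruple has all the required properties, and Proposition \ref{step} is proved.

\section{Eliminating the exponentials}\label{solving}

It remains to prove Proposition \ref{solve}. We may assume that all the exponential conditions are over one field $K$. Index them by $i$, and include their parts (E1) and (E2) among the linear conditions. A linear condition is the conjunction of conditions on the separate components $\alpha_p$.

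Let $\mathbf T$ be the $\QQ$-torus obtained from $\prod_i\mathbb T_i$ by restriction of scalars, and put
\[
\Gamma=\prod_i\Hom(Q_{1,i},\Delta_i)\le\mathbf T(\QQ).
\]
If $\alpha$ satisfies the linear conditions, the various $b(\alpha)$ combine to an element $b(\alpha)\in\wh\Gamma$. Its component in $\Gamma\otimes\Z_p$ is an affine function $b(\alpha_p)$ of $\alpha_p$.

We have $\mathbf T(\QQ_p)=\prod_i\prod_{\PP\mid p}\mathbb T_i(K_\PP)$. Let $\pi_p$ be the projection to the factors with $\PP\in\Pi_i$; it is the identity for almost all $p$. Its restriction to $\Gamma$ extends to a continuous homomorphism on $\wh\Gamma$, which we also call $\pi_p$. The conditions (E3) at the primes above $p$ are polynomial equations in the pair $(\alpha_p,\pi_p\,b(\alpha))$. Call these equations $\mathcal X_p$.

\medskip
\emph{The sentences.}
A \emph{test} consists of a $\QQ$-subtorus $\mathbf T_0\le\mathbf T$, a subgroup $\Gamma_0\le\Gamma\cap\mathbf T_0(\QQ)$, an element $\gamma\in\Gamma$ and an integer $r\ge1$. Let $\mathcal T_p$ be the closure of the group of those elements of $\pi_p\mathbf T_0(\QQ_p)$ whose coordinates are all units. It is compact, and contains $\pi_p\wh{\Gamma_0}$. Consider the statement
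\begin{description}
\item[$\Phi_p$:] there exists $\beta_p\in\Gamma_0\otimes\Z_p$ such that for every $t\in\mathcal T_p$ there is an isomorphism $a:Q'\otimes\Z_p\to Q\otimes\Z_p$ for which
\begin{itemize}
\item $a$ satisfies the linear conditions at $p$;
\item $b(a)=\gamma\beta_p^{\,r}$ in $\Gamma\otimes\Z_p$;
\item the pair $(a,\pi_p(\gamma)t^r)$ satisfies $\mathcal X_p$.
\end{itemize}
\end{description}
No exponentials appear here. Using presentations of $\Gamma$ and $\Gamma_0$, an integral basis of $\oo$, and generators for the finitely many primes outside the $\Pi_i$, we can write $\Phi_p$ as a first-order sentence about $\QQ_p$, the same sentence for all $p$. So by Theorem \ref{ax} we can decide whether the test \emph{succeeds}, meaning that $\Phi_p$ holds for every $p$. Our procedure runs through all tests and stops when one succeeds.

\medskip
\emph{If a test succeeds, the conditions are solvable.}
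Choose $\beta_p$ for each $p$, and put $\beta=(\beta_p)\in\wh{\Gamma_0}$. Now for each $p$ take $t=\pi_p(\beta)$, and let $\alpha_p$ be a corresponding $a$. Then $\alpha=(\alpha_p)$ satisfies the linear conditions, and $b(\alpha)=\gamma\beta^r$. So $\pi_p\,b(\alpha)=\pi_p(\gamma)t^r$, and (E3) holds.

\medskip
\emph{If the conditions are solvable, some test succeeds.}
Let $\alpha$ be a solution. Let $\mathbf X$ be the $\QQ$-variety of pairs $(a,u)$, with $a$ a linear isomorphism $Q'\otimes\QQ\to Q\otimes\QQ$ and $u\in\mathbf T$, such that $a$ satisfies the linear conditions tensored with $\QQ$ and $(a\phi_i^{-1}|_{P_i},u_i)\in X_i$ for all $i$. For almost all $p$ we have
\begin{equation}\label{onX}
(\alpha_p,\pi_p\,b(\alpha))\in\mathbf X(\QQ_p).
\end{equation}
So $\mathbf X$ is nonempty. It is thus a coset of the $\QQ$-group $\mathbf S$ of pairs $(a,u)\in\mathrm{GL}(Q\otimes\QQ)\times\mathbf T$ such that $a$ stabilizes $L\otimes\QQ$ and acts trivially on $(Y/L)\otimes\QQ$ for each linear condition, and $(a|_{P_i},u_i)\in S_i$ for all $i$. Let $\mathbf T_0$ be the image in $\mathbf T$ of the identity component of $\mathbf S$, and put $\Gamma_0=\Gamma\cap\mathbf T_0(\QQ)$.

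A character $\psi$ of $\mathbf T/\mathbf T_0$ takes only finitely many values on $\mathbf X$. By (\ref{onX}), the element $\psi(b(\alpha))\in\wh{\psi(\Gamma)}$ is congruent to one of these values modulo almost every prime of a suitable number field. By Lemma \ref{kummer} it equals one of them, so it lies in $\psi(\Gamma)$. A basis of such characters embeds $\Gamma/\Gamma_0$ in $\prod_\psi\psi(\Gamma)$, as a closed subgroup. Hence $b(\alpha)\in\Gamma\wh{\Gamma_0}$, and so for any $r$ we can write
\begin{equation}\label{root}
b(\alpha)=\gamma\beta^r,\qquad\gamma\in\Gamma,\quad\beta\in\wh{\Gamma_0}.
\end{equation}

A maximal $\QQ$-torus of $\mathbf S$ maps onto $\mathbf T_0$. So there is a $\QQ$-homomorphism $\sigma=(\sigma_1,\sigma_2):\mathbf T_0\to\mathbf S$ with $\sigma_2(t)=t^e$ for some $e\ge1$. By (E1) and (E2), $\mathbf S$ acts unipotently on each $(P_i/\ker\chi_i)\otimes\QQ$. Therefore the torus $\sigma_1(\mathbf T_0)$ acts trivially on these spaces.

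Call $t_0\in\mathbf T_0(\QQ_p)$ \emph{harmless} if $\sigma_1(t_0)$ lies in $\mathrm{GL}(Q\otimes\Z_p)$, and composing with it preserves both the linear conditions at $p$ and the function $b$. By what has just been said, for almost all $p$ every $t_0$ with unit coordinates is harmless: we need only avoid the denominators of $\sigma_1$ and the torsion of the groups $Q/L$. For each of the other primes, every $t_0$ close enough to $1$ is harmless. Now $\pi_p\sigma_2$ is a surjective homomorphism from $\mathbf T_0$ to the $\QQ_p$-torus $\pi_p\mathbf T_0$, so it is open on $\QQ_p$-points; and $\mathcal T_p$ is a compact subgroup of the target. We may therefore choose one multiple $r$ of $e$ such that, for every $p$, each element of $\mathcal T_p^{\,r}$ has the form $\pi_p\sigma_2(t_0)$ with $t_0$ harmless.

With this $r$, take $\gamma$ and $\beta$ as in (\ref{root}). To verify $\Phi_p$, let $\beta_p$ be the $p$-component of $\beta$. Given $t\in\mathcal T_p$, choose a harmless $t_0$ with $\pi_p\sigma_2(t_0)=(t\,\pi_p(\beta)^{-1})^r$, and put $a=\sigma_1(t_0)\alpha_p$. Then $a$ satisfies the linear conditions at $p$, and $b(a)=b(\alpha_p)=\gamma\beta_p^{\,r}$. Finally,
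\[
(a,\pi_p(\gamma)t^r)=\big(\sigma_1(t_0),\pi_p\sigma_2(t_0)\big)\cdot\big(\alpha_p,\pi_p\,b(\alpha)\big)
\]
satisfies $\mathcal X_p$, because $S_iX_i=X_i$ for each $i$. So the test succeeds.

This proves Proposition \ref{solve}, and with it Theorems \ref{modules} and \ref{metab}.

\section{Derived length three}

Here we prove Theorem \ref{three}. By \cite{GK}, it is undecidable whether a finite set of Wang tiles admits a doubly periodic tiling of the plane.

Given such a set, label the tiles by nonzero residues modulo an odd prime $\ell$. Choose a prime $p\equiv1\pmod\ell$, and $\zeta\in\mathbb F_p^*$ of order $\ell$. Call $(i,j,k)\in(\Z/\ell)^3$ \emph{forbidden} unless its entries are tiles that fit together at the positions $(0,0)$, $(1,0)$, $(0,1)$. For each forbidden triple choose an integer polynomial $f$ in three variables that, modulo $p$, takes the value $1$ at $(\zeta^i,\zeta^j,\zeta^k)$ and $0$ at every other triple of powers of $\zeta$. Put
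\[
H=\langle x,y,t,b\ ;\ [x,y],\ [x,t],\ [y,t],\ b^\ell,\ b^tb\rangle.
\]
Let $G$ be obtained from $H$ by adding a generator $c$ and the relators
\[
c^p,\quad[c,x],\quad[c,y],\quad c^{1+b+\cdots+b^{\ell-1}},\quad c^{f(b,b^x,b^y)}\ \ (\text{all }f),
\]
with the products taken in any fixed order. Killing $c$ gives back $H$. Finitely generated profinite groups are Hopfian. So $G$ and $H$ have the same finite quotients of derived length at most $3$ if and only if $c$ dies in every such quotient of $G$. We show that this happens exactly when there is no periodic tiling.

Suppose that $c\ne1$ in such a quotient $\Gamma$. As $\ell$ is odd, $b\in\Gamma'$. In any quotient where $b$ and $c$ commute we have $c^\ell=c^p=1$, so $c=1$ there. This shows first that $c\in\Gamma'$, and then that $c\in\Gamma''$. Hence the normal closure of $c$ is an elementary abelian $p$-group, on which the elements $b^{x^iy^j}$ act as commuting operators of order dividing $\ell$. Decompose $c$ into joint eigenvectors. Each eigencharacter is a function $\omega:\Z^2\to\Z/\ell$, and it is periodic because $\Gamma$ is finite. The set of those $\omega$ that occur in $c$ is nonempty. It is invariant under translation, since $x$ and $y$ fix $c$. The last relators say that none of its members has a forbidden triple at the origin. So each of them is a periodic tiling.

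Conversely, let $\omega$ be a tiling with period $m$ in both directions. Let $B$ be the base group of $(\Z/\ell)\wr(\Z/m)^2$, and extend this wreath product by an involution $t$ that inverts $B$ and centralizes the top group. The result is a finite metabelian quotient $E$ of $H$. It acts on the additive group $\mathbb F_p[B]$, with $B$ acting by multiplication and $x,y,t$ by automorphisms. Let $c$ be the sum of the primitive idempotents that correspond to the distinct translates of $\omega$. Then $c\ne0$, and all the relators of $G$ hold in $\mathbb F_p[B]\rtimes E$, which has derived length at most $3$. This completes the proof.

\end{document}
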